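# Unique continuation for form-bounded first order terms in three dimensions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We prove unique continuation in three dimensions for the Laplacian with first order terms that are only assumed to be form-bounded, with small local bound. Such coefficients can fail to belong to $L^p$ on every open set, for every $p>2$. They therefore lie outside the scope of Wolff's $L^3$ theorem and its refinements.

Let $\Omega\subset\mathbb R^3$ be open and connected, and let $0\le W\in L^2_{loc}(\Omega)$. We consider $u\in H^1_{loc}(\Omega;\mathbb C^N)$ satisfying, in the sense of distributions,
$$\Delta u=g+\operatorname{div}F,\qquad |F|\le W|u|,\qquad |g|\le W|\nabla u|+W^2|u|.\tag{1.1}$$

**Definition.** $W$ has *form bound $\varepsilon$* on an open set $U$ if
$$\int W^2|\phi|^2\,dx\le\varepsilon\int|\nabla\phi|^2\,dx,\qquad \phi\in C_c^\infty(U).\tag{1.2}$$
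A point $x_0$ is *regular* for $W$ if $W^2/|x-x_0|$ is integrable near $x_0$.

Condition (1.2) makes the lower order terms in (1.1) small perturbations of the Dirichlet form. A point fails to be regular only where a Newtonian potential is infinite, so the non-regular points form a set of capacity zero. We say that $u$ vanishes to infinite order at $x_0$ if $\int_{B(x_0,r)}|u|^2=O(r^m)$ for every $m$.

**Theorem 1.** *There is an absolute constant $\varepsilon_0>0$ with the following property. Suppose that each point of $\Omega$ has a neighborhood on which $W$ has form bound $\varepsilon_0$, and that $u$ satisfies (1.1). If $u$ vanishes on a set of positive measure, or vanishes to infinite order at a regular point, then $u\equiv0$.*

Behind this is a three-ball inequality with absolute constants, Theorem 2 in §3.

For the inequality $|\Delta u|\le|Vu|$, Simon [14] conjectured unique continuation in the Kato class, and Sawyer [13] proved it in dimension three. The $L^{n/2}$ theorem is in [8], and Morrey classes are treated in [3]. Kinzebulatov and Shartser [9] asked whether unique continuation holds whenever the self-adjoint Schrödinger operator is well defined. They proved it in dimension three when $|V|$ has small local form bound.

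First order terms are harder, since $L^p$–$L^q$ Carleman inequalities for the gradient stop short of the critical exponent [1, 7]. Wolff reached $W\in L^3$ in $\mathbb R^3$, with strong unique continuation at every point [15], and then $W\in L^n$ in $\mathbb R^n$ for continuation from open sets [16]. Lu and Wolff [12] allowed small weak $L^n$ norms. Variable coefficients and divergence terms are treated in [10], and quantitative estimates for exponents above $n$ in [2]. The exponent $n$ cannot be lowered on the Lebesgue scale [11]. To our knowledge, the first order counterpart of [9] has remained open. An example covered by Theorem 1 is any $W=W(x_3)$ in $L^2_{loc}(\mathbb R)$. Our proof needs the form bound to be small, and it does not treat arbitrary $W\in L^2_{loc}(\mathbb R^3)$.

By Poincaré's inequality, the hypothesis on $W$ holds if $W^2$ is locally infinitesimally form-bounded with respect to $-\Delta$. Theorem 1 thus applies to the following equations.

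- The magnetic Schrödinger equation $(i\nabla+A)^2u+Vu=0$, with $W^2=|A|^2+|V|$. No condition on $\operatorname{div}A$ or $\operatorname{curl}A$ is needed.
- The Dirac equation $-i\alpha\cdot\nabla u=Qu$, for every matrix potential $Q$ that is infinitesimally bounded relative to $-i\alpha\cdot\nabla$. Here $F_j=i\alpha_jQu$ and $W=\sqrt3\,\|Q\|$.
- The equation $\operatorname{div}(\gamma\nabla u)=0$, for $\gamma\in H^1_{loc}$ bounded above and below, with $W=|\nabla\log\gamma|$.

We first reduce Theorem 1 to a local statement. Throughout, $C$, $c$ and the constants implicit in $\lesssim$ and $\simeq$ are absolute. Theorem 2 will give an absolute $\varepsilon_1>0$ for which the following holds.

> $(*)$ If $W$ has form bound $\varepsilon_1$ on $B(x_0,2R)\subset\Omega$, if $\int_{B(x_0,R)}W^2|x-x_0|^{-1}dx\le\varepsilon_1$, and if $u$ vanishes to infinite order at $x_0$, then $u=0$ on $B(x_0,R/4)$.

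Test (1.1) with $\zeta^2\bar u$, where $\zeta$ is a cutoff, and apply (1.2) to $\zeta u$. If the form bound on $B_{2r}$ is small, this gives
$$\int_{B_r}\big(|\nabla u|^2+W^2|u|^2\big)\lesssim r^{-2}\int_{B_{2r}}|u|^2.\tag{1.3}$$
Suppose that $\{u=0\}$ has positive measure, and choose a density point $x_0$ of this set that is regular. As in [4], Sobolev's inequality and (1.3) give, for balls centered at $x_0$,
$$\int_{B_r}|u|^2\le|B_r\cap\{u\ne0\}|^{2/3}\|u\|^2_{L^6(B_r)}\le o(1)\int_{B_{2r}}|u|^2 .$$
Hence $u$ vanishes to infinite order at $x_0$. In both cases of Theorem 1, $(*)$ with small $R$ now shows that the largest open set $Z\subset\Omega$ on which $u=0$ is nonempty.

Suppose that $p\in\Omega\cap\partial Z$, and let $W$ have form bound $\varepsilon_0$ on $B(p,\varrho)\subset\Omega$. Take $x_0\in Z$ with $|x_0-p|<\varrho/20$, and put $r=\operatorname{dist}(x_0,\partial Z)$. We may replace $W$ by $0$ on $B(x_0,r)$. Applying (1.2) to a cutoff then gives
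$$\int_{B(x_0,8r)}W^2|x-x_0|^{-1}dx\le C\varepsilon_0 .$$
If $\varepsilon_0=\varepsilon_1/C$, then $(*)$ implies $B(x_0,2r)\subset Z$, a contradiction. So $Z=\Omega$, and it remains to prove $(*)$.

The idea is to build the Carleman weight $\psi$ out of the measure $\mu=W^2dx$. Put $\lambda=|\nabla\psi|$. Hörmander's $L^2$ method [6] gains a lower bound $\kappa$ for the traces of $\nabla^2\psi$ on two-planes. To absorb the right side of (1.1), $\kappa$ must dominate the averages of $W^2$ over balls of radius $1/\lambda$.

In the plane one would solve $\Delta\psi=CW^2$, as in the familiar argument for $\bar\partial$. In higher dimensions the Hessian of $\log|x-y|$ still has nonnegative trace on every two-plane; see [5]. In dimension three, a smoothed logarithmic potential of $\lambda\mu$ gives exactly the required gain. Since $\lambda$ depends on $\psi$, this is a nonlinear equation for the weight.

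In §2 we solve that equation, using (1.2), and show that the solution has no critical points. In §3 we prove the Carleman estimate and $(*)$. In §4 we show that the word "regular" cannot be removed from Theorem 1.

## 2. A weight adapted to the coefficients

In this section $\mu=W^2dx$ is a nonzero measure supported in $\{|x|\ge1\}$, with
$$\int|\phi|^2d\mu\le\varepsilon\int|\nabla\phi|^2dx\quad(\phi\in C_c^\infty(\mathbb R^3)),\qquad\int\frac{d\mu}{|x|}\le\varepsilon .\tag{2.1}$$
The parameters $L\ge8$ and $M\ge1$ will be fixed in §3, and the constants in this section do not depend on them. We assume that $\delta=M\varepsilon$ is below a small absolute constant, and that $\tau\ge\tau_0$, where $\tau_0\ge L^2$ is large.

The first condition in (2.1) says that $\|W(-\Delta)^{-1}W\|\le\varepsilon$. Hence, with $Th(x)=\int|x-y|^{-1}h(y)\,d\mu(y)$,
$$\|T\|_{L^2(\mu)\to L^2(\mu)}\le4\pi\varepsilon,\qquad \mu(B(x,r))\lesssim\varepsilon r ,\tag{2.2}$$
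where the second bound follows by testing with a cutoff.

Let $\theta(r)=1-(1+r^2)^{-1/4}$. Then $0\le\theta\le\min(1,r)$ and $0\le r\theta'\le\min(\frac12,2\theta)$. For $\ell\ge0$ set
$$\Gamma(x,y,\ell)=\ell\left[\theta\Big(\frac{\ell|x-y|}L\Big)\frac{x-y}{|x-y|^2}+\frac{x}{|x|(|x|+|y|)}\right].$$
This kernel satisfies
$$|\Gamma|\le\min\Big(\frac{2\ell}{|x-y|},\ \frac{\ell^2}L+\frac\ell{|x|}\Big),\qquad|\partial_\ell\Gamma|\le\frac3{|x-y|},\qquad|\nabla_x\Gamma|\lesssim\frac{\ell}{|x-y|^2}+\frac\ell{|x|^2}.\tag{2.3}$$

**Proposition 2.1.** *There is a function $\lambda\ge0$ with $\int\lambda^2|y|\,d\mu\le4\varepsilon\tau^2$ such that the vector field*
$$f(x)=\frac{\tau x}{|x|^2}+M\int\Gamma(x,y,\lambda(y))\,d\mu(y)\tag{2.4}$$
*satisfies $|f|=\lambda$ $\mu$-a.e. The measure $\nu=M\lambda\mu$ has mass at most $2\delta\tau$.*

**Proof.** Separating the cases $|x|\le2|y|$ and $|x|>2|y|$, we have
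$$\frac{|x|^{1/2}}{|y|^{1/2}|x-y|}\le\frac{\sqrt2}{|x-y|}+\frac2{|x|^{1/2}|y|^{1/2}} .$$
By (2.1) and (2.2), $T$ therefore has norm at most $20\varepsilon$ on $L^2(|y|d\mu)$. By (2.3), the map $\lambda\mapsto|f|$ has Lipschitz constant at most $60\delta\le\frac12$ on the nonnegative functions in this space. It sends $0$ to $\tau/|x|$, whose norm is at most $\varepsilon^{1/2}\tau$. Its fixed point has the stated bound, and the estimate for $\nu$ follows from the Cauchy–Schwarz inequality. ∎

By (2.3), the integral in (2.4) converges absolutely for every $x\ne0$. From now on we put $\lambda(x)=|f(x)|$ for all $x\neq0$, and $s(x)=L/\lambda(x)$. We call $y$ *near* $x$ if $\frac12\le|y|/|x|\le2$, and *far* from $x$ otherwise.

The integral in (2.4) need not be pointwise small compared with the first term. However, each dyadic scale changes $f$ by only a small relative amount.

**Proposition 2.2.** *For all $x\ne0$,*
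$$\tau^{3/4}\le|x|\lambda(x)\le\tau^2,\tag{2.5}$$
*and in particular $s(x)\le|x|/2$. If $y$ is near $x$, then*
$$\max\Big(\frac{\lambda(x)}{\lambda(y)},\frac{\lambda(y)}{\lambda(x)}\Big)\lesssim\Big(1+\frac{|x-y|}{s(x)}\Big)^{1/16}.\tag{2.6}$$

**Proof.** Fix $x$, and write $R=|x|$ and $B_r=B(x,r)$. Let $r_0$ be the largest power of $2$ not exceeding $R/4$. Below, $r$ and $t$ run over the powers of $2$ in $(0,r_0]$. Let $f_r^x$ be the field (2.4) with the integration restricted to $\mathbb R^3\setminus B_r$, and put
$$a_r=|f^x_r(x)|,\qquad b_r^2=\frac1{\varepsilon r}\int_{B_r}\lambda^2d\mu .$$
By (2.2), $\nu(B_r)\lesssim\delta rb_r$. By Proposition 2.1, $a_{r_0}\simeq\tau/R$ and $b_{r_0}\lesssim\tau/R$.

The first bound in (2.3) gives
$$|f^x_{r/2}(x)-f^x_r(x)|\lesssim\delta b_r\min\Big(1,\ \frac{rb_r}L+\frac rR\Big).\tag{2.7}$$
The third bound, applied on dyadic shells, gives for $x'\in B_{r/2}$
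$$|f^x_r(x')-f^x_r(x)|\lesssim\frac{\tau r}{R^2}+\delta\sum_{t\ge r}\frac rt\,b_t .\tag{2.8}$$
Also $|f-f_r^x|\le2MT(\lambda1_{B_r})$. Take $L^2(\mu)$ norms over $B_{r/2}$, and use $\lambda=|f|$ and (2.2). We obtain
$$b_{r/2}\lesssim a_r+\frac{\tau r}{R^2}+\delta\sum_{t\ge r}\frac rt\,b_t .\tag{2.9}$$

Let $\gamma=1/40$. We claim that, for an absolute $C_0$ and all $r$,
$$b_r\le C_0a_r,\qquad 2^{-\gamma}\le a_{r/2}/a_r\le2^\gamma .\tag{2.10}$$
The first inequality holds at $r_0$ if $C_0$ is large. Suppose that it holds for all $t\ge r$. If $C_0\delta$ is small, (2.7) gives the second inequality for all $t\ge r$. Hence $a_t\le(t/r)^\gamma a_r$ and $\tau r/R^2\lesssim(r/R)^{1-\gamma}a_r$. Now (2.9) gives
$$b_{r/2}\le C_1(1+C_0\delta)a_{r/2},$$
with $C_1$ independent of $C_0$. Choosing $C_0\ge2C_1$, and then $\delta$ small, closes the induction.

By (2.10), $ra_r$ decreases geometrically as $r$ is halved, starting from $r_0a_{r_0}\simeq\tau$. Let $r_*$ be the largest $r$ with $ra_r\le L$. Then $r_*a_{r_*}\simeq L$. For $r\le r_*$, the right side of (2.7) is $\lesssim\delta(r/r_*)^{1-\gamma}a_r$, and these relative increments are summable. Since $f_r^x(x)\to f(x)$, we conclude that $a_r\simeq\lambda(x)$ for $r\le r_*$, and that $r_*\simeq s(x)$. Consequently, for all $r$,
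$$\max\Big(\frac{a_r}{\lambda(x)},\frac{\lambda(x)}{a_r}\Big)\lesssim\Big(1+\frac r{s(x)}\Big)^\gamma .\tag{2.11}$$
Taking $r=r_0$ proves (2.5) for large $\tau$.

Now let $y\ne x$ be near $x$, let $d=|x-y|$, and let $c_0$ be a small absolute constant. If $d<c_0R$, take $r\in[4d,8d)$. The symmetric difference of $B(x,r)$ and $B(y,r)$ lies in $B(x,2r)\setminus B(y,r/2)$, so $|f_r^y(y)-f_r^x(y)|\lesssim\delta a_r$. Together with (2.8), this gives
$$|f^y_r(y)-f_r^x(x)|\le C(c_0^{1-\gamma}+\delta)a_r\le a_r/2 .$$
If $d\ge c_0R$, then the initial radii at $x$ and $y$ are comparable to $d$, and the initial values of $a$ are both comparable to $\tau/R$.

In either case, apply (2.11) at both points. The left side $q$ of (2.6) satisfies
$$q\lesssim\Big(1+\frac d{s(x)}\Big)^\gamma\Big(1+\frac d{s(y)}\Big)^\gamma\le q^\gamma\Big(1+\frac d{s(x)}\Big)^{2\gamma}.$$
Since $2\gamma/(1-\gamma)<1/16$, this proves (2.6). ∎

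We can now define the weight. Let $k(r)=\int_0^r\theta(t)\,dt/t$. The function $z\mapsto k(|z|)$ is smooth on $\mathbb R^3$, and for $1\le j\le4$,
$$|\nabla^jk(|z|)|\lesssim(1+|z|)^{-j},\qquad|\nabla^j(k(|z|)-\log|z|)|\lesssim|z|^{-j-1/2}\quad(|z|\ge1).\tag{2.12}$$
Set
$$\Phi_y(x)=k\Big(\frac{|x-y|}{s(y)}\Big)-k\Big(\frac{|y|}{s(y)}\Big)+\log\Big(1+\frac{|x|}{|y|}\Big),$$
$$\kappa_y(x)=\frac1{2s(y)^2}\Big(1+\frac{|x-y|^2}{s(y)^2}\Big)^{-5/4}+\frac{|y|}{|x|(|x|+|y|)^2},$$
and
$$\psi=\tau\log|x|+\int\Phi_y\,d\nu(y),\qquad\kappa=\int\kappa_y\,d\nu(y).$$
By (2.5), $s$ is bounded below on the support of $\nu$. Thus $\psi$ and $\kappa$ are smooth on $\mathbb R^3\setminus0$, $\kappa>0$, and $\nabla\psi=f$.

We also use the cylindrical metric $|x|^{-2}dx^2$, with covariant derivative $\bar\nabla$ and Laplacian $\bar\Delta$. Norms of barred derivatives are taken in this metric. Note that $\bar\nabla^2\log|x|=0$, and that $|\bar\nabla^j\phi|\lesssim\sum_{i=1}^j|x|^i|\nabla^i\phi|$ for $j\le4$. Put
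$$\Lambda=|\bar\nabla\psi|=|x|\lambda,\qquad K=|x|^2\kappa .$$

**Proposition 2.3.**

(i) *The trace of $\nabla^2\psi$ on every two-plane is at least $\kappa$.*

(ii) $-C\delta\tau\le\psi(x)-\tau\log|x|\le4\delta\tau\log(1+|x|)$.

(iii) $|\nabla\kappa|\lesssim\lambda\kappa/L$, *and* $\kappa(x)\gtrsim ML^{-2}\lambda(x)^3\,\mu\big(B(x,1/\lambda(x))\big)$.

(iv) *There is a function $h$ such that*
$$|\bar\nabla^2\psi|\le h\lesssim\Lambda^2,\qquad|\bar\nabla^3\psi|\lesssim\Lambda h,\qquad h+h^2+|\bar\nabla^4\psi|\lesssim\Lambda^2K/L .$$

**Proof.** (i) A radial function with derivative $\vartheta(r)/r$ has Hessian eigenvalues $\vartheta'/r-\vartheta/r^2$, $\vartheta/r^2$, $\vartheta/r^2$. If $r\vartheta'\le2\vartheta$, the sum of any two is at least $\vartheta'/r$. Apply this with $\vartheta=\theta(r/s(y))$ and with $\vartheta=r/(r+|y|)$, which produce the two terms of $\kappa_y$, and with $\vartheta=\tau$.

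(ii) Since $0\le rk'\le1$ and $|y|\ge1$,
$$-\log_+\frac{|y|}{|x-y|}\le\Phi_y(x)\le2\log(1+|x|).$$
This gives the upper bound. For far $y$, the logarithm on the left is at most $\log2$. For near $y$, (2.2) gives $\int_{near}\log_+^2(|y|/|x-y|)\,|y|^{-1}d\mu\lesssim\varepsilon$. The lower bound follows from the Cauchy–Schwarz inequality and Proposition 2.1.

(iii) Write $\rho=s(y)+|x-y|$ and $\beta=\rho/s(y)$, so that $\kappa_y\gtrsim\rho^{-2}\beta^{-1/2}$. For near $y$, (2.6) with $x$ and $y$ interchanged gives
$$\rho\gtrsim s(x)\,\beta^{15/16}.\tag{2.13}$$
For far $y$ we have $\rho\ge|x|/2\ge s(x)$. Hence $|\nabla\kappa_y|\lesssim(\rho^{-1}+|x|^{-1})\kappa_y\lesssim\kappa_y/s(x)$. For $y\in B(x,1/\lambda(x))$ we have $\lambda(y)\simeq\lambda(x)$ and $\kappa_y(x)\gtrsim\lambda(x)^2/L^2$, which gives the lower bound.

(iv) Consider first the far $y$. If $|x|\le|y|/2$, then $|\bar\nabla^j\Phi_y|\lesssim|x|/|y|$. If $|x|\ge2|y|$, then (2.12) gives
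$$|\bar\nabla^j(\Phi_y-2\log|x|)|\lesssim(s(y)/|x|)^{1/2}+|y|/|x| .$$
In both cases,
$$|\bar\nabla^j\Phi_y|\lesssim|x|^2\kappa_y\lesssim1,\qquad j=2,3,4 .$$
The far contributions to these three derivatives of $\psi$ are therefore bounded by a function $h_1\lesssim\min(K,\tau)$. Since $\Lambda^2\ge\tau^{3/2}\ge L\tau$, we have $h_1\lesssim\Lambda^2$ and $h_1+h_1^2\lesssim\Lambda^2K/L$.

For near $y$ we have $\rho\lesssim|x|$. The near contribution to $|\bar\nabla^j\psi|$ is thus $\lesssim|x|^jI_j$, where $I_j=\int_{near}\rho^{-j}d\nu$. By (2.13),
$$I_3\lesssim I_2/s(x),\qquad|x|^{-2}I_2\lesssim I_4\lesssim\kappa/s(x)^2 .\tag{2.14}$$
Let $\alpha=1+|x-y|/s(x)$. By (2.6), $\lambda(y)\lesssim\lambda(x)\alpha^{1/16}$ and $\beta\gtrsim\alpha^{15/16}$. Using (2.2) on dyadic shells, we get
$$J:=\int_{near}\frac{\beta^{1/2}}{\rho^{2}}\,d\nu=\frac M{L^2}\int_{near}\frac{\lambda(y)^3}{\beta^{3/2}}\,d\mu\lesssim\frac{M\lambda(x)^3}{L^2}\int\alpha^{-39/32}d\mu\lesssim\frac{\delta\lambda(x)^2}L .$$
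Clearly $I_2\le J$, and the Cauchy–Schwarz inequality gives $I_2^2\lesssim J\kappa$. Together with (2.14), these bounds prove (iv) with $h=h_1+C|x|^2I_2$. ∎

## 3. The three-ball inequality

In this section $B_r$ denotes a ball centered at the origin. We prove the following.

**Theorem 2.** *There are absolute positive constants $\varepsilon_1,\tau_0,c,C$ with the following property. Suppose that $u$ satisfies (1.1) in $B_2$, that $W$ has form bound $\varepsilon_1$ there, and that $\int_{B_1}W^2|x|^{-1}dx\le\varepsilon_1$. Then, for $0<r\le\frac14$ and $\tau\ge\tau_0$,*
$$\|u\|_{L^2(B_{1/4})}\le Ce^{-c\tau}\|u\|_{L^2(B_1)}+r^{-C\tau}\|u\|_{L^2(B_r)} .\tag{3.1}$$

The hypotheses of $(*)$ are invariant under translation and scaling. So $(*)$ follows from (3.1) by letting $r\to0$ and then $\tau\to\infty$.

For the next two propositions we keep the setting of §2, and write
$$w=|x|^2e^{2\psi},\qquad\|z\|_*^2=\int w\,\kappa\,\big(\lambda^2|z|^2+|\nabla z|^2\big)\,dx .$$

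**Proposition 3.1.** *If $L$ is a sufficiently large absolute constant, then*
$$\|z\|_*^2\lesssim\int w|\Delta z|^2dx$$
*for all $z\in H^2$ with compact support in $\mathbb R^3\setminus0$.*

**Proof.** We may assume that $z$ is smooth, scalar and real. In this proof all integrals and inner products refer to the cylindrical metric. Put $v=e^\psi|x|^{1/2}z$. Since $(\bar\Delta-\frac14)(|x|^{1/2}z)=|x|^{5/2}\Delta z$, we have $e^\psi|x|^{5/2}\Delta z=Pv$, where $P=P_s+P_a$ and
$$P_s=\bar\Delta+\Lambda^2-\tfrac14,\qquad P_a=-2\bar\nabla\psi\cdot\bar\nabla-\bar\Delta\psi .$$
Let $H=\bar\nabla^2\psi$, $n=\bar\nabla\psi/\Lambda$ and $m=H(n,n)$. Integration by parts gives
$$\|Pv\|^2=\|P_sv\|^2+\|P_av\|^2+4\int\big(H(\bar\nabla v,\bar\nabla v)+m\Lambda^2v^2\big)-\int(\bar\Delta^2\psi)v^2 .\tag{3.2}$$

With $\sigma=-\log|x|$, the two Hessians are related by
$$H=\nabla^2\psi-d\sigma\otimes d\psi-d\psi\otimes d\sigma+(\nabla\sigma\cdot\nabla\psi)\,dx^2 .$$
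The last three terms have total trace zero on any two-plane containing $\nabla\psi$. Proposition 2.3(i) therefore gives
$$H(\xi,\xi)+m|\xi|^2\ge K|\xi|^2\qquad(\xi\perp n).$$
In particular $K\le2h$. Setting $b=m-K/2$, we have $|b|\le2h$ and
$$H(\bar\nabla v,\bar\nabla v)+b|\bar\nabla v|^2\ge\tfrac12K|\bar\nabla v|^2-Ch|\partial_nv||\bar\nabla v| .\tag{3.3}$$
Pairing $P_sv$ with $bv$ yields
$$\int m\Lambda^2v^2=\int\big(\tfrac12K\Lambda^2v^2+b|\bar\nabla v|^2\big)+\langle P_sv,bv\rangle+\int\big(\tfrac14b-\tfrac12\bar\Delta m\big)v^2-\tfrac12\int v\,\bar\nabla K\cdot\bar\nabla v .\tag{3.4}$$

We insert (3.3) and (3.4) into (3.2) and estimate the error terms. Since $2\Lambda\partial_nv=-P_av-(\bar\Delta\psi)v$,
$$4Ch|\partial_nv||\bar\nabla v|\le|P_av|^2+C'h^2\big(v^2+\Lambda^{-2}|\bar\nabla v|^2\big).$$
Also $4|\langle P_sv,bv\rangle|\le\|P_sv\|^2+16\int h^2v^2$. Differentiating $m=H(\bar\nabla\psi,\bar\nabla\psi)/\Lambda^2$ twice gives
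$$|\bar\Delta m|+|\bar\Delta^2\psi|\lesssim|\bar\nabla^4\psi|+\frac{h|\bar\nabla^3\psi|}\Lambda+\frac{h^3}{\Lambda^2}\lesssim|\bar\nabla^4\psi|+h^2 .$$
Finally, Proposition 2.3(iii) and (2.5) give $|\bar\nabla K|\lesssim\Lambda K/L$. By Proposition 2.3(iv), we arrive at
$$\|Pv\|^2\ge\Big(2-\frac CL\Big)\int K\big(\Lambda^2v^2+|\bar\nabla v|^2\big).$$
Fix $L\ge C$. The cylindrical volume element is $|x|^{-3}dx$ and $\Lambda\ge1$, so rewriting this inequality in terms of $z$ gives the assertion. ∎

The right side of (1.1) need not belong to $L^2$. We deal with this by subtracting local Newtonian potentials.

**Proposition 3.2.** *There are absolute choices of $M$ and $\varepsilon$ for which the following holds. Let $U\in H^1$ have compact support in $\mathbb R^3\setminus0$. Suppose that $\Delta U=g+\operatorname{div}F+\mathcal E$, where $\mathcal E\in L^2$ and*
$$|F|\le W|U|,\qquad|g|\le W\big(|\nabla U|+2|U|/|x|\big)+W^2|U| .\tag{3.5}$$
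*Then $\|U\|_*^2\lesssim\int w|\mathcal E|^2dx$.*

**Proof.** By (2.6), $\lambda\simeq\lambda(x)$ on $B(x,s(x))$. We may therefore choose balls $D_j=B(x_j,1/\lambda_j)$, with $\lambda_j=\lambda(x_j)$, such that the balls $\frac12D_j$ cover $\mathbb R^3\setminus0$ and the balls $4D_j$ have bounded overlap. On $4D_j$, each of $\lambda$, $\kappa$ and $w$ is comparable to its value at $x_j$. Thus, with $w_j=w(x_j)$ and $\kappa_j=\kappa(x_j)$,
$$\|U\|_*^2\simeq\sum_jw_j\kappa_jN_j^2,\qquad N_j^2=\int_{2D_j}\big(|\nabla U|^2+\lambda_j^2|U|^2\big).$$

Take a partition of unity $\phi_j\in C_c^\infty(D_j)$, and cutoffs $\chi_j\in C_c^\infty(4D_j)$ equal to $1$ on $2D_j$, with derivatives of order $i\le2$ bounded by $C\lambda_j^i$. Put $\mathcal F_j=\phi_j(g+\operatorname{div}F)$ and $z_j=-(4\pi|x|)^{-1}*\mathcal F_j$. Only finitely many $\mathcal F_j$ are nonzero.

By (2.1), $\|WU\|_{L^2(D_j)}\lesssim\varepsilon^{1/2}N_j$. Hence $G_j=|\nabla U|+\lambda_j|U|+W|U|$ has norm $\lesssim N_j$ in $L^2(D_j)$. For any test function $\phi$, (3.5) gives
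$$|\langle\mathcal F_j,\phi\rangle|\lesssim\int_{D_j}\big(WG_j|\phi|+W|U||\nabla\phi|\big).\tag{3.6}$$

We use (3.6) in two ways. First, by (2.1), its right side is $\lesssim\varepsilon^{1/2}N_j\|\nabla\phi\|_2$. Together with Hardy's inequality, this gives
$$\|\nabla z_j\|_2+\lambda_j\|z_j\|_{L^2(4D_j)}\lesssim\varepsilon^{1/2}N_j .\tag{3.7}$$
Second, for $x\notin2D_j$ we take $\phi$ to be $|x-\cdot|^{-1}$ or one of its derivatives. The Cauchy–Schwarz inequality gives
$$\lambda_j|z_j(x)|+|\nabla z_j(x)|\lesssim\lambda_j^2\,\mu(D_j)^{1/2}N_j .$$
By Proposition 2.3(iii), it follows that
$$\|[\Delta,\chi_j]z_j\|_2^2\lesssim\lambda_j^3\,\mu(D_j)N_j^2\lesssim\frac{L^2}M\,\kappa_jN_j^2 .\tag{3.8}$$

The function $z=U-\sum\chi_jz_j$ satisfies $\Delta z=\mathcal E-\sum[\Delta,\chi_j]z_j\in L^2$, so Proposition 3.1 applies to it. With (3.7) and (3.8), we obtain
$$\|U\|_*^2\le C\int w|\mathcal E|^2dx+C\Big(\frac{L^2}M+\varepsilon\Big)\|U\|_*^2 .$$
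Choose $M$ large. Then choose $\varepsilon$ so small that the last term can be absorbed and $\delta=M\varepsilon$ is as small as §2 requires. ∎

**Proof of Theorem 2.** By a cutoff and Hardy's inequality, $W1_{B_1}$ has form bound $C\varepsilon_1$ on $\mathbb R^3$. We apply the Kelvin transform. Let $x^*=x/|x|^2$, and let $O_x$ be the reflection in the plane $x^\perp$. For $|x|>1$, put
$$\tilde u=\frac{u(x^*)}{|x|},\qquad\tilde W=\frac{W(x^*)}{|x|^2},\qquad\tilde F=\frac{O_xF(x^*)}{|x|^3},\qquad\tilde g=\frac{g(x^*)}{|x|^5}-\frac{x\cdot\tilde F}{|x|^2}.$$
Put $\tilde W=0$ for $|x|\le1$. The Dirichlet integral is invariant under this transform, and
$$(\nabla u)(x^*)=|x|^3O_x\big(\nabla\tilde u+\tilde u\,x/|x|^2\big).$$
It follows that $\Delta\tilde u=\tilde g+\operatorname{div}\tilde F$ in $\{|x|>1\}$, with the bounds (3.5) for $\tilde u$ and $\tilde W$. The form bound and the integral $\int W^2|x|^{-1}dx$ are also invariant.

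Enlarge $\tilde W^2$ by adding $\varepsilon_11_{\{1\le|x|\le2\}}$. For a suitable absolute $\varepsilon_1$, the measure $\mu=\tilde W^2dx$ then satisfies (2.1) with $\varepsilon$ as in Proposition 3.2. By (2.5) and the second term of $\kappa_y$, we have $\kappa\gtrsim\varepsilon_1|x|^{-3}$ for $|x|\ge1$. Proposition 2.3(ii) now gives
$$w\kappa\lambda^2\gtrsim\varepsilon_1\,4^{2\tau}e^{-C\delta\tau}|x|^{-4},\qquad|x|\ge4 .\tag{3.9}$$

Let $\chi$ be a cutoff equal to $1$ on $\{3\le|x|\le2/r\}$ and supported in $\{2\le|x|\le4/r\}$. Then $U=\chi\tilde u$ satisfies the hypotheses of Proposition 3.2, with
$$|\mathcal E|\lesssim|\nabla\chi|\big(|\nabla\tilde u|+\tilde W|\tilde u|\big)+|\Delta\chi||\tilde u| .$$
The support of $\mathcal E$ lies in two shells, whose images under inversion are contained in $B_{1/2}$ and $B_{r/2}$. By (1.3) and Proposition 2.3(ii),
$$\int w|\mathcal E|^2dx\lesssim3^{2\tau}e^{C\delta\tau}\|u\|^2_{L^2(B_1)}+r^{-C\tau}\|u\|^2_{L^2(B_r)} .$$
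On the other hand, $|\tilde u|^2|x|^{-4}dx=|u(x^*)|^2dx^*$. So (3.9) gives
$$\|U\|_*^2\gtrsim\varepsilon_1\,4^{2\tau}e^{-C\delta\tau}\|u\|^2_{L^2(B_{1/4}\setminus B_{r/2})} .$$
We may assume that $\delta$ was chosen so small that $e^{C\delta}<4/3$. Proposition 3.2 then gives (3.1), once $\|u\|_{L^2(B_{r/2})}$ is added to both sides. This proves Theorem 2, and with it Theorem 1. ∎

## 4. Non-uniqueness at exceptional points

For zeroth order terms, a small form bound gives strong unique continuation at every point [9]. With first order terms this fails, however small the bound. The mechanism is the concentration of spherical harmonics near a great circle, as in Wolff's counterexample [17]. For systems it gives a short construction.

**Proposition 4.1.** *There are $u\in C^1(B_1;\mathbb C^4)$ and $W\in L^2_{loc}(B_1)$, with $W$ locally bounded away from the origin, such that*
$$|\Delta u|\le W|\nabla u|+W^2|u| .$$
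*The function $u$ vanishes only at $0$, where it vanishes to infinite order. The form bound of $W$ on $B_r$ tends to $0$ with $r$.*

**Proof.** For $l\ge2$, choose a smooth function $q_l(\omega_3)$ on $S^2$ with $0\le q_l\le1$, equal to $1$ for $|\omega_3|\le l^{-1/2}$ and to $0$ for $|\omega_3|\ge2l^{-1/2}$. Consider the operator $-\Delta_{S^2}-\sigma lq_l$ on functions of the form $y(\omega_3)e^{il\varphi}$, where $\varphi$ is the longitude. Its lowest eigenvalue is simple. The corresponding eigenfunction $Y_{l,\sigma}$ can be chosen smooth in $\sigma$. It vanishes only at the poles and satisfies $|\nabla_{S^2}Y_{l,\sigma}|\ge l|Y_{l,\sigma}|$.

For $\sigma=0$ the eigenvalue is $l(l+1)$ and the eigenfunction is $(\omega_1+i\omega_2)^l$. A fixed fraction of its $L^2$ mass lies in $\{q_l=1\}$. By the variational principle, the eigenvalue decreases to $(l-1)l$ at some $\sigma_l\le C$. For $0\le\sigma\le\sigma_l$ we write it as $a(a+1)$, with $l-1\le a\le l$.

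Let $\mathcal R$ be the rotation by $\pi/2$ about the $x_1$-axis, and put $Z_{l,\sigma}=(Y_{l,\sigma},Y_{l,\sigma}\circ\mathcal R)$. This function has no zeros. Regard it as taking values in $\mathbb C^2\oplus0$ for even $l$, and in $0\oplus\mathbb C^2$ for odd $l$.

We join $Z_{l-1,0}$ to $Z_{l,0}$ in two steps. First follow
$$\cos\alpha\,Z_{l-1,0}+\sin\alpha\,Z_{l,\sigma_l},\qquad0\le\alpha\le\pi/2,$$
along which $a=l-1$. Then decrease $\sigma$ from $\sigma_l$ to $0$. Concatenating these paths smoothly, we obtain a family $(a(p),Z(p,\cdot))$, $p\ge0$, such that $a(p)\to\infty$, $Z$ has no zeros, and
$$|\Delta_{S^2}Z+a(a+1)Z|\le C\,1_{E(p)}\,|\nabla_{S^2}Z| .\tag{4.1}$$
Here $E(p)$ is a union of two bands whose area tends to $0$ as $p\to\infty$.

Write $x=e^{-t}\omega$, so that $|x|^2\Delta=\partial_t^2-\partial_t+\Delta_{S^2}$. For a smooth nondecreasing function $p(t)\to\infty$ with $p'\le1$, set
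$$u(x)=\exp\Big(-\int_0^ta(p(t'))\,dt'\Big)\,Z(p(t),\omega).$$
Since $Z$ has no zeros, (4.1) gives
$$|x|^2|\Delta u|\le C\,1_{E(p(t))}\,|x||\nabla u|+\Theta(p(t))\big(|p'|+|p''|\big)|u|$$
for some continuous function $\Theta$.

Let $p(t)$ increase so slowly that $\eta(t)^2:=\Theta(p)(|p'|+|p''|)$ tends to $0$, and that $a$, $Z$ and their derivatives up to order two are $O(e^t)$. Then $u$, $\nabla u$ and $\Delta u$ are $O(|x|^m)$ for every $m$. The required inequality holds in $B_1$ with
$$W(x)=\frac{C\,1_{E(p(t))}(\omega)+\eta(t)}{|x|}.$$
Integration in polar coordinates shows that $\|W\|_{L^{3,\infty}(B_r)}\to0$ as $r\to0$. Finally, the embedding $\dot H^1\subset L^{6,2}$ gives
$$\int W^2|\phi|^2\lesssim\|W\|^2_{L^{3,\infty}(B_r)}\|\nabla\phi\|_2^2,\qquad\phi\in C_c^\infty(B_r).\qquad∎$$

In this example the origin is the only point that is not regular for $W$, and it is the only zero of $u$.
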